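\documentclass[oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\E{\mathbb E}
\def\X{\mathcal X}\def\A{\mathcal A}\def\B{\mathcal B}\def\F{\mathcal F}
\def\G{\mathbf G}\def\one{\mathbf 1}
\def\al{\alpha}\def\la{\lambda}\def\La{\Lambda}\def\ep{\epsilon}\def\De{\Delta}
\def\les{\lesssim}\def\Im{\operatorname{Im}}
\def\jp#1{\langle#1\rangle}\def\norm#1{\|#1\|}

\begin{document}
\title[Generic scattering for the focusing cubic NLS]{Generic scattering for the
focusing cubic nonlinear Schr\"odinger equation on $\R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the generic behavior of arbitrarily large solutions to the focusing
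cubic nonlinear Schr\"odinger equation on $\R^2$, when data are measured by the
critical Strichartz norm $\norm{e^{it\De}u_0}_{L^4_{t,x}}$. We show that the data
of global scattering solutions form an open dense set, so that blow-up is nowhere
dense. We also show that every $L^2$ datum lies within distance $\ep$ of a datum
whose solution obeys a spacetime bound polynomial in $1/\ep$. No symmetry is
assumed, and the proof needs no information on the profile or the rate of blow-up.
\end{abstract}
\maketitle

\section{Introduction}
We study the focusing cubic nonlinear Schr\"odinger equation on $\R^2$:
\begin{equation}\label{NLS}\tag{NLS}
iu_t+\De u+|u|^2u=0,\qquad u(0)=u_0.
\end{equation}
The scaling $u\mapsto\la u(\la^2t,\la x)$ preserves both the conserved mass
$M(u)=\int|u|^2dx$ and the spacetime norm $L^4_{t,x}$. The latter governs the
Cauchy problem \cite{CW}: a solution continues as long as this norm is finite, and
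it scatters to a free wave if the norm is finite on $[0,\infty)$.

Let $Q$ be the ground state, the positive radial decaying solution of
$\De Q-Q+Q^3=0$. All solutions with $M(u)<M(Q)$ scatter \cite{KTV,Dodson}. Above
this mass, solutions can blow up in finite time \cite{Glassey}. Their behavior is
well understood when the mass is close to $M(Q)$. In that range, Perelman
\cite{Perelman} (in one dimension) and Merle and Rapha\"el
\cite{MR1,MR2,Raphael} established the log--log regime and its stability in $H^1$.
Colliander and Rapha\"el \cite{CR} extended this stability to $H^s(\R^2)$ for every
$s>0$. The faster solutions of Bourgain and Wang \cite{BW} are unstable \cite{MRS}.

Much less is known at large mass. Kwak and Kwon \cite{KK} recently excluded
blow-up at the self-similar rate for all $L^2$ solutions, and proved a sharp
time-averaged log--log bound for radial ones. Zhang \cite{Zhang} proved that an
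$H^1$ blow-up solution concentrates at finitely many points and converges in $L^2$
away from them. These theorems constrain every blow-up, but they do not say what a
typical large solution does. The usual route to that question is to classify the
possible blow-up profiles and test the stability of each. At large mass no such
classification is available.

In this paper we answer the question, without any classification, in the topology
in which the local theory is naturally set. Let $\X$ be the completion of the
Schwartz class $\mathcal S(\R^2)$ under the norm
\[
\norm{u_0}_\X=\norm{e^{it\De}u_0}_{L^4(\R\times\R^2)}.
\]
This \emph{critical Strichartz space} is invariant under scaling, translations and
Galilean boosts, and contains $L^2$ densely. Norms of this type have long been used
to solve NLS beyond $L^2$; see for instance \cite{VV}. The equation is locally
well-posed in $\X$, and small data scatter. We say that $u_0$ \emph{scatters
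forward} if its solution $u$ belongs to $L^4([0,\infty)\times\R^2)$. In that case
$\norm{u(t)-e^{it\De}u_+}_{L^2}\to0$ as $t\to\infty$ for some $u_+\in u_0+L^2$.

\begin{thm}[Generic scattering]\label{thm:generic}
The set of $u_0\in\X$ for which the solution to \eqref{NLS} is global and scatters
in both time directions is open and dense in $\X$.
\end{thm}

Thus blow-up solutions, solitary waves and all other non-scattering solutions,
whatever their mass, together form a closed nowhere dense set. Density follows from
a quantitative statement which is uniform on balls of $L^2$.

\begin{thm}[Polynomial bounds after a small perturbation]\label{thm:quant}
There is an absolute constant $C$ with the following property. Let $M\ge1$ and
$0<\ep\le\ep_0(M)$. For every $u_0\in L^2(\R^2)$ with $M(u_0)\le M$, there is
$w\in\mathcal S(\R^2)$ with
\[
\norm w_\X\le\ep,\qquad\norm w_{L^2}\le\ep^{-C},
\]
such that the solution $u$ to \eqref{NLS} with data $u_0+w$ exists on $[0,\infty)$
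and
\[
\norm u_{L^4([0,\infty)\times\R^2)}\le\ep^{-4}.
\]
\end{thm}

\begin{cor}[Instability of every blow-up]\label{cor}
Let $u$ be an $L^2$ solution to \eqref{NLS} which blows up at time $T<\infty$.
There are $w_n\in\mathcal S(\R^2)$ with $\norm{w_n}_\X\to0$ such that the solutions
$u_n$ with data $u(0)+w_n$ scatter forward, while $u_n\to u$ in
$L^4([0,T']\times\R^2)$ for every $T'<T$.
\end{cor}

\begin{rem}
The topology matters. The perturbation $w$ is small in the critical Strichartz norm
but may be large in $L^2$. Theorem~\ref{thm:generic} is false in $H^s$ for $s>0$,
by the stability results quoted above. We do not decide whether it holds in the
$L^2$ topology, and we treat only dimension two.
\end{rem}

The proof rests on the gap between the exponents $3$ and $4$. We construct a free
wave of very high frequency whose cubic self-interaction acts as a smooth localized
source. Placed with amplitude $a$ at a concentration of the solution, it removes a
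mass of order $a^3$ from the rest of the solution. It adds only $a^4$, up to
logarithms, to $\norm w_\X^4$. Hence about $a^{-3}$ such waves would remove all the
mass, at a total cost of about $a$. Since a solution with large spacetime norm has
many concentrations, that norm cannot become large.

The main difficulty is that all the waves must be present in the initial data. Each
one slightly perturbs the earlier evolution, which may be arbitrarily unstable, and
so moves the concentration at which it was aimed. We therefore do not try to follow
the original solution. We aim the waves at the concentrations of the
\emph{perturbed} solution, and solve the resulting self-consistency problem by
Brouwer's theorem. This requires error estimates that hold for all placements at
once, which we obtain from random phases.

Several ideas come from elsewhere. The detection of concentration by wave packets
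goes back to Bourgain \cite{Bourgain}. The resonances we use are the frequency
rectangles of \cite{CKSTT}. Producing a slow force from fast oscillations is
familiar in control theory \cite{AS,Sarychev} and in convex integration \cite{DLS}.
One estimate is C\'ordoba's Kakeya argument \cite{Cordoba}. The statement itself is
analogous to Christodoulou's theorem on the instability of naked singularities
\cite{Christodoulou}.

\section{Preliminaries}
\subsection{Notations}
The letters $C,c>0$ denote absolute constants which may change from line to line.
We write $A\les B$ for $A\le CB$, and indicate further dependence by subscripts.
Set $\jp x=(1+|x|^2)^{1/2}$ and $\jp{f,g}=\int_{\R^2}f\bar g\,dx$. We abbreviate
$L^p(I)=L^p(I\times\R^2)$ and $L^p=L^p(\R\times\R^2)$. Spatial norms carry the
subscript $x$ from now on. A \emph{free wave} is a solution of $if_t+\De f=0$.
For an interval $I$, put
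\begin{gather*}
\La_I(f_1,f_2,f_3,f_4)=\int_I\int_{\R^2}f_1\bar f_2f_3\bar f_4\,dx\,dt,\\
\norm v_{Y(I)}=\norm v_{L^\infty_tL^2_x(I\times\R^2)}
+\norm{(i\partial_t+\De)v}_{L^{4/3}(I)}.
\end{gather*}
The Strichartz estimate gives $\norm v_{L^4(I)}\les\norm v_{Y(I)}$. Integrating
$\partial_t\jp{v,\phi}$ gives
\begin{equation}\label{holder}
|\jp{v(t)-v(t'),\phi}|\les|t-t'|^{1/4}\norm v_{Y(I)}\norm\phi_{H^2_x},
\qquad t,t'\in I,\quad|t-t'|\le1.
\end{equation}

\subsection{Local theory}
Let $\mathcal Df(t)=i\int_0^te^{i(t-s)\De}f(s)\,ds$, which maps $L^{4/3}$ to
$C_tL^2_x\cap L^4$. By a solution we mean a function $u$ which is in $L^4$ on
compact time intervals and satisfies $u=e^{it\De}u_0+\mathcal D(|u|^2u)$. The
following facts are standard. They follow from the contraction principle in $L^4$,
applied on successive intervals where that norm is small, and they involve the data
only through $e^{it\De}u_0\in L^4$.

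\begin{lem}\label{lem:local}
Every $u_0\in\X$ has a unique solution on a maximal interval $[0,T)$. If
$\norm u_{L^4([0,T))}<\infty$, then $T=\infty$. Moreover:
\begin{enumerate}
\item If $\norm{u_0}_\X$ is small, then $u$ is global and
$\norm{u-e^{it\De}u_0}_{L^4}\les\norm{u_0}_\X^3$.
\item Let $I=[0,T']$ or $[0,\infty)$. Suppose that $\norm{\tilde u}_{L^4(I)}\le B$
and $\tilde u=e^{it\De}u_0+\mathcal D(|\tilde u|^2\tilde u)+e$ on $I$. If
$\norm e_{L^4(I)}$ is small depending on $B$, then $u$ exists on $I$ and
$\norm{u-\tilde u}_{L^4(I)}\les_B\norm e_{L^4(I)}$.
\end{enumerate}
\end{lem}

\subsection{The symmetry group}
Let $\G$ be the group of transformations $g=(\zeta,\la,t_0,x_0,\xi)$, with
$|\zeta|=1$ and $\la>0$, given by
\[
(gf)(t,x)=\frac\zeta\la\,e^{i\xi\cdot(x-x_0)-i|\xi|^2(t-t_0)}
f\Big(\frac{t-t_0}{\la^2},\frac{x-x_0-2\xi(t-t_0)}\la\Big).
\]
It preserves free waves. It also preserves $L^4(I)$, $Y(I)$ and $\La_I$, provided
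the interval is transformed accordingly. We put
$|g|=\la+\la^{-1}+|t_0|+|x_0|+|\xi|$. Apart from its phase, $g^{-1}g'$ has
parameters
\begin{equation}\label{relative}
\frac{\la'}\la,\qquad\frac{t_0'-t_0}{\la^2},\qquad
\frac{x_0'-x_0-2\xi(t_0'-t_0)}\la,\qquad\la(\xi'-\xi).
\end{equation}
Let $\Phi(t,x)=\jp t^{-1}\jp{x/\jp t}^{-3}$. A free wave with Schwartz data is
bounded pointwise by $\Phi$ times a fixed Schwartz seminorm of the data.

\begin{lem}\label{lem:decay}
For $g\in\G$, we have $\norm{\Phi\cdot g\Phi}_{L^2}\les|g|^{-c}$.
\end{lem}
\begin{proof}
We may assume that $\rho=|g|^{1/24}$ is large. Outside
$D=\{|t|\le\rho,\ |x|\le\rho^2\}$, the $L^4$ norm of $\Phi$ is $O(\rho^{-1/4})$.
It therefore suffices to show
$\norm{\one_D\cdot g\one_D}_{L^2}\les\rho^{-1/2}$. Comparing volumes bounds this
norm by $C\rho^{5/2}\min(\la,\la^{-1})$, so we may assume
$\rho^{-3}\le\la\le\rho^3$. On the support of the product we then have
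$|t-t_0|\le\rho^7$ and $|x-x_0-2\xi(t-t_0)|\le\rho^5$. Thus the support has measure
$O(\rho^9/|\xi|)$, which suffices if $|\xi|\ge\rho^{16}$. If $|\xi|<\rho^{16}$, a
nonempty support would force $|t_0|+|x_0|\les\rho^{23}$, contrary to
$|g|=\rho^{24}$.
\end{proof}

\subsection{Wave packets}
Let $\psi$ be the free wave with data $\psi_0=(2/\pi)^{1/2}e^{-|x|^2}$, which has
unit mass. We use the refined Strichartz inequality
\cite[Proposition~4.24]{KV}:
\begin{equation}\label{refined}
\norm{e^{it\De}f}_{L^4}\les\norm f_{L^2_x}^{3/4}
\Big(\sup_q|q|^{-3/22}\norm{e^{it\De}f_q}_{L^{11/2}}\Big)^{1/4}.
\end{equation}
Here $q$ runs over dyadic squares and $\widehat{f_q}=\one_q\widehat f$.

\begin{lem}\label{lem:packets}
Let $I$ be a compact interval, $K\ge2$, $0<\delta<1$ and $\norm v_{Y(I)}\le K$.
There are intervals $J_l\subset I$, elements $g_l\in\G$ and numbers $|b_l|\le K$,
with $1\le l\les(K/\delta)^C$, such that
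\[
v_\delta=\sum_lb_l\one_{J_l}\,g_l\psi\qquad\text{satisfies}\qquad
\norm{v-v_\delta}_{L^4(I)}\le\delta.
\]
\end{lem}
\begin{proof}
Suppose first that $\norm f_{L^2_x}\le1$ and $\norm{e^{it\De}f}_{L^4}\ge\eta$.
Use \eqref{refined} and interpolate $L^{11/2}$ between $L^4$ and $L^\infty$. This
gives a square with $|q|^{-1/2}\norm{e^{it\De}f_q}_{L^\infty}\gtrsim\eta^C$. After
applying a symmetry, this says $|\jp{f,\phi}|\gtrsim\eta^C$, where
$\widehat\phi=\one_{[0,1]^2}$. Let
$Vf(x_0,\xi)=\jp{f,e^{i\xi\cdot x}\psi_0(x-x_0)}$. The map $V$ is a multiple of an
isometry into $L^2(\R^4)$, and $V\phi\in L^{3/2}(\R^4)$. Hence
\[
|\jp{f,\phi}|\les\norm{Vf}_{L^3(\R^4)}\les\norm{Vf}_{L^\infty(\R^4)}^{1/3}.
\]
Thus $|\jp{f,(g\psi)(0)}|\gtrsim\eta^C$ for some $g\in\G$. Subtracting the
projection of $f$ on this function lowers its mass by at least $c\eta^{2C}$. By
iteration, $e^{it\De}f$ is within $\eta$ in $L^4$ of a sum of $O(\eta^{-C})$
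packets $g\psi$, with coefficients of modulus at most one.

Now split $I$ into $p$ intervals on which
$\norm{(i\partial_t+\De)v}_{L^{4/3}}\le Kp^{-3/4}$. Replace $v$ on each of them by
the free wave with the same value at the left endpoint. The total error in $L^4(I)$
is $O(Kp^{-1/2})$. Take $p\sim C(K/\delta)^2$, and apply the preceding paragraph to
each free wave divided by $K$, with $\eta=\delta/(2pK)$.
\end{proof}

\section{Free waves that act as sources}\label{sec:waves}
In this section $\theta\in(0,1)$ is fixed, and $N$ is an integer which is large
depending on $\theta$.

\subsection{A random free wave}
Let $\gamma(y)=e^{-y^2}$. On the line, consider the free waves
\[
G(s,y)=e^{is\partial_y^2}\gamma,\qquad e_m(s,y)=e^{imy-im^2s}G(s,y-2ms).
\]
We have $|G(s,y)|\les\jp s^{-1/2}e^{-cy^2/\jp s^2}$ and
$\norm{\sum_{m\in\Z}b_me_m}_{L^2_y}\les\norm b_{\ell^2}$.

For integers $0\le j<\theta N$ and $N\le m<2N$, let $\omega_{jm}$ and
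$\omega'_{jm}$ be independent angles, uniformly distributed on $\R/2\pi\Z$. Put
\[
\Psi_j=N^{-1/2}\sum_me^{i\omega_{jm}}e_m,\qquad
\Psi_j'=N^{-1/2}\sum_me^{i\omega'_{jm}}e_m.
\]
Let $R_j$ be the rotation of $\R^2$ by the angle $\pi\sqrt2\,j$. We define
\begin{equation}\label{W}
W(t,x)=\sum_j\big(\Psi_j\otimes G+G\otimes\Psi_j'+\Psi_j\otimes\Psi_j'\big)
(t-j/N,R_jx),
\end{equation}
where $(f\otimes f')(s,y)=f(s,y_1)f'(s,y_2)$. This is a free wave on $\R^2$. Every
Schwartz seminorm of $W(0)$ is bounded by a power of $N$, uniformly in the angles.
In particular $|W|\le N^C\Phi$.

We use two facts about a trigonometric polynomial $P$ of total degree at most $8$
in any number of independent angles:
\begin{equation}\label{prob}
\E|P-\E P|^2\le\E|\nabla_\omega P|^2,\qquad
(\E|P|^p)^{1/p}\les_p(\E|P|^2)^{1/2}\quad(p<\infty).
\end{equation}
The first is Poincar\'e's inequality. The second follows from the
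hypercontractivity of the Poisson semigroup on the circle \cite{Weissler}, which
tensorizes.

\begin{lem}\label{lem:W}
Let $\sigma=\E|W|^2$. Then
\begin{equation}\label{sigma}
\norm{\sigma(t)}_{L^2_x}\les\jp t^{-1}\log^2N.
\end{equation}
If $\partial_\nu$ is the derivative in the angles along a unit vector $\nu$, then
\begin{equation}\label{lip}
\norm{\partial_\nu W}_{L^4}\les N^{-1/4}.
\end{equation}
\end{lem}
\begin{proof}
Let $\varrho(s,y)=\E|\Psi_j(s,y)|^2=N^{-1}\sum_m|G(s,y-2ms)|^2$. Summing the
Gaussians gives
\[
\varrho(s,y)\les\ell^{-1}\jp{y/\ell}^{-2},\qquad\ell=1+N|s|.
\]
The terms of \eqref{W} are orthogonal as random variables, so
\[
\sigma=\sum_j\big(\varrho\otimes|G|^2+|G|^2\otimes\varrho
+\varrho\otimes\varrho\big)(t-j/N,R_jx).
\]
Fix $t$, and sort the indices into $O(\log N)$ classes according to the dyadic size
$L$ of $1+|Nt-j|$. A class is contained in a range of $O(n)$ consecutive integers,
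where $n=\min(L,N)$, and $n/L\les\jp t^{-1}$.

Within a class, each term of the third type has $L^2_x$ norm $O(1/L)$. Their sum is
therefore $O(\jp t^{-1})$. Let $T_j$ denote the terms of the first type; the second
type is the same. Then $\norm{T_j}_{L^2_x}^2\les(L\jp t)^{-1}$. For $j\ne j'$, bound
both factors $\varrho$ by $C/L$ and use the two transverse coordinates as variables
of integration. This gives
\[
\int T_jT_{j'}\,dx\les\frac1{L^2\,|\sin(\pi\sqrt2(j-j'))|}.
\]
The points $k\sqrt2$, $|k|\les n$, are $c/n$-separated modulo one. Hence
\[
\Big\|\sum_jT_j\Big\|_{L^2_x}^2\les\frac n{L\jp t}+\frac{n^2\log N}{L^2}
\les\frac{\log N}{\jp t^2}.
\]
Summing over the classes proves \eqref{sigma}.

Next write $\partial_\nu W=\sum_jF_j$ according to \eqref{W}, and let $\nu_j$ be the
part of $\nu$ with first index $j$. Each $F_j$ is a free wave with
$\norm{F_j}_{L^2_x}\les N^{-1/2}|\nu_j|$. At time $j/N$, the wave $F_j$ consists of
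Gaussians of width $O(1)$ centered at the origin. At that time the Gaussians in
$F_{j'}$ have width $O(1)$ and centers at distance at least $2|j-j'|$ from the
origin. Therefore
\[
|\jp{F_j,F_{j'}}|\les N^Ce^{-c|j-j'|^2}|\nu_j||\nu_{j'}|.
\]
Use this for $|j-j'|>\sqrt N$, and Cauchy--Schwarz otherwise. We obtain
$\norm{\partial_\nu W}_{L^2_x}^2\les N^{-1/2}$, and \eqref{lip} follows from the
Strichartz estimate.
\end{proof}

By \eqref{prob}, \eqref{sigma} and Minkowski's inequality,
\begin{equation}\label{moments}
\big(\E\norm W_{L^4}^6\big)^{1/6}\les\norm\sigma_{L^2}^{1/2}\les\log N.
\end{equation}

\subsection{The mean source}
Counting phases shows that $\E W=\E W^2=0$. In $|W|^2W$, the only products with
nonzero mean are those of $\Psi_j\otimes G$, $G\otimes\Psi_j'$ and
$\overline{\Psi_j\otimes\Psi_j'}$ with a common index $j$. Thus
\begin{equation}\label{H}
H:=\E(|W|^2W)=\sum_jk_N(t-j/N,R_jx),\qquad
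k_N=2(\varrho G)\otimes(\varrho G).
\end{equation}
By \eqref{moments}, $\norm H_{L^{4/3}}\les\log^3N$. To describe $H$ for large $N$,
set
\[
k(\tau,y)=2\prod_{i=1}^2\gamma(y_i)\int_1^2\gamma(y_i-2\mu\tau)^2\,d\mu,
\qquad k^\flat(y)=\int_\R k(\tau,y)\,d\tau.
\]
Let $h$ be the average of $k^\flat$ over all rotations. It is a fixed positive
function, independent of $N$ and $\theta$. It and its derivatives have Gaussian
decay.

\begin{lem}\label{lem:source}
For every compact interval $J$ and every $v\in Y(J)$,
\[
\Big|\int_J\jp{H(t)-\one_{[0,\theta]}(t)h,\,v(t)}\,dt\Big|
\les N^{-1/8}\norm v_{Y(J)}.
\]
\end{lem}
\begin{proof}
Normalize $\norm v_{Y(J)}=1$. We have
$|k_N(s,y)|\les\jp s^{-3}e^{-c(|y|^2+N^2s^2)/\jp s^2}$. For $|s|\le1$, comparing
the sum over $m$ with the integral over $\mu=m/N$, and $G$ with $\gamma$, gives
\[
|k_N(s,y)-k(Ns,y)|\les N^{-1}e^{-c(|y|^2+N^2s^2)}.
\]
Hence we may replace $k_N(s,y)$ by $k(Ns,y)$ in \eqref{H}, with a total error
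$O(N^{-1})$ in $L^1_tL^2_x$.

The function $k^\flat$ is even. Expand it in angular Fourier series, and use that
sums of $e^{2\pi il\sqrt2j}$ over consecutive $j$ are $O(|l|)$ for $l\ne0$. For any
set of consecutive indices this yields
\begin{equation}\label{weyl}
\Big\|\sum_j(k^\flat\circ R_j-h)\Big\|_{L^2_x}\les1.
\end{equation}

Divide the indices into $O(\sqrt N)$ groups of $\lfloor\sqrt N\rfloor$ consecutive
ones, and divide $[0,\theta]$ into the corresponding intervals. The contribution of
a group to either source has $L^1_tH^2_x$ norm $O(N^{-1/2})$. It is $O(N^{-10})$
outside the tripled interval. We may therefore discard the last group, and all
groups whose tripled interval is not contained in $J$, with total error
$O(N^{-1/2})$. For each remaining group we freeze $v$ at one time of its interval.
By \eqref{holder}, this costs $O(N^{-1/2}N^{-1/8})$. The two time integrals then
differ by $O(N^{-1})$, by \eqref{weyl}. Summing over the groups completes the proof.
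\end{proof}

\subsection{Choice of the phases}
Let $\A$ be the set of \emph{sites}
$\al=(\zeta_\al,\la_\al,t_\al,x_\al,\xi_\al)\in\G$ with
\[
\zeta_\al\in\{\pm1,\pm i\},\quad\la_\al\in2^\Z,\quad
t_\al\in\theta\la_\al^2\Z,\quad x_\al\in\theta\la_\al\Z^2,\quad
\xi_\al\in\theta\la_\al^{-1}\Z^2.
\]
We put $I_\al=[t_\al,t_\al+\theta\la_\al^2]$. By \eqref{relative}, for $g\in\G$ and
$\rho\ge2$,
\begin{equation}\label{count}
\#\{\al\in\A:|g^{-1}\al|\le\rho\}\les(\rho/\theta)^C.
\end{equation}
Let $\widetilde W_\al$ be the image under $\al$ of a copy of $W$, the copies for
different sites being independent. We now choose deterministic waves that imitate
this random family.

\begin{prop}\label{prop:phases}
For each $\al\in\A$ there is a realization $W^\al$ of $W$, with only finitely many
distinct realizations occurring, such that $W_\al=\al W^\al$ has the following
property. For every interval $J$ and all
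$f_1,\dots,f_4\in\{W_\al:\al\in\A\}\cup\{g\psi:g\in\G\}$,
\begin{equation}\label{tuple}
\big|\La_J(f_1,f_2,f_3,f_4)
-\E\La_J(\tilde f_1,\tilde f_2,\tilde f_3,\tilde f_4)\big|\le N^{-1/8}.
\end{equation}
Here $\tilde f=\widetilde W_\al$ if $f=W_\al$, and $\tilde f=f$ if $f=g\psi$.
\end{prop}
\begin{proof}
Write $f_l=g_lF_l$, where $F_l$ is $\psi$ or a realization of $W$. By
Lemma~\ref{lem:decay} and H\"older's inequality, there is an absolute $C_1$ such
that both terms in \eqref{tuple} are $O(N^{-1})$ as soon as
$|g_l^{-1}g_{l'}|>N^{C_1}$ for some $l,l'$. This holds for any choice of
realizations.

Join two distinct sites if $|\al^{-1}\beta|$ and $|\beta^{-1}\al|$ are both at most
$N^{C_1}$. By \eqref{count}, this graph has a proper coloring with $N^C$ colors.
Take one independent copy of $W$ for each color, and let $W^\al$ be the copy with
the color of $\al$. In every quadruple not yet treated, distinct sites have
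distinct colors. The second term in \eqref{tuple} is then the expectation of the
first.

Applying $g_1^{-1}$, we may assume $|g_l|\le N^{C_1}$ for all $l$. Since
$|f_1|\le N^C\Phi$, we may also assume $J\subset[-N^C,N^C]$, with error
$O(N^{-1})$. On this range $\La_J$ is $N^C$-Lipschitz in the parameters of the $g_l$
and the endpoints of $J$, uniformly in the angles. It is therefore enough to
arrange $|\La_J-\E\La_J|\le\frac12N^{-1/8}$ for $N^C$ choices of colors, group
elements and intervals.

For one such choice, $\La_J$ is a trigonometric polynomial of degree at most $8$.
By H\"older's inequality, \eqref{lip} and \eqref{moments},
\[
\E|\nabla_\omega\La_J|^2\les N^{-1/2}\log^6N.
\]
By \eqref{prob} and Markov's inequality, the probability of failure is
$O_p((N^{-1/8}\log^3N)^p)$ for every $p$. For a large absolute $p$, the union of the
$N^C$ events has probability less than one.
\end{proof}

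We fix these waves. The next lemma bounds the cost of using many of them.

\begin{lem}\label{lem:cost}
Let $\B\subset\A$ have at most $n$ elements, where $n\ge2$. Suppose that each time
belongs to at most $B$ of the intervals $I_\al$, $\al\in\B$. If $0\le z_\al\le1$,
then
\[
\Big\|\sum_{\al\in\B}z_\al W_\al\Big\|_{L^4}^4
\les_{B,\theta}n\log^2n\,\log^4N+n^4N^{-1/8}.
\]
\end{lem}
\begin{proof}
By \eqref{tuple}, up to the last term the left side equals
$\E\norm{\sum z_\al\widetilde W_\al}_{L^4}^4$. By \eqref{prob}, independence and
\eqref{sigma}, this expectation is at most
\[
C\Big\|\sum_\al\E|\widetilde W_\al|^2\Big\|_{L^2}^2
\les\log^4N\,\Big\|\sum_\al\la_\al^{-1}
\jp{(t-t_\al)/\la_\al^2}^{-1}\Big\|_{L^2_t}^2.
\]
The summand is at most $C_\theta\sum_{k\ge0}b_{\al,k}$, where
$b_{\al,k}=2^{-k}|I_\al|^{-1/2}\one_{2^kI_\al}$ and $2^kI_\al$ is the concentric
dilate. The triangle inequality gives
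$\norm{\sum_\al b_{\al,k}}_{L^2_t}\le n2^{-k/2}$. On the other hand, let $f\ge0$
have Hardy--Littlewood maximal function $f^*$. Then
\[
\sum_\al\int fb_{\al,k}\,dt\les\sum_\al|I_\al|^{1/2}\inf_{I_\al}f^*
\le\sum_\al\norm{f^*}_{L^2_t(I_\al)}\les(Bn)^{1/2}\norm f_{L^2_t}.
\]
By duality, $\norm{\sum_\al b_{\al,k}}_{L^2_t}\les(Bn)^{1/2}$. Summing the smaller
of the two bounds over $k$ gives $O_B(n^{1/2}\log n)$.
\end{proof}

\section{Draining the mass}\label{sec:drain}
For a function $v$ and a site $\al$, we define
\[
c_\al(s)=\Im\jp{h,(\al^{-1}v)(s)},\qquad0\le s\le\theta.
\]
This quantity depends only on $v(t)$ at the time $t=t_\al+\la_\al^2s\in I_\al$. We
first show that it is the rate at which $W_\al$ removes mass from $v$.

\subsection{The mass balance}
\begin{prop}\label{prop:mass}
Let $u_0\in L^2_x$ and $0<a\le1$. Let $F=a\sum_{\al\in\B}z_\al W_\al$, where
$\B\subset\A$ is finite and $0\le z_\al\le1$. Let $u$ solve \eqref{NLS} on $J=[0,t]$
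with data $u_0+F(0)$, and put $v=u-F$. If $K\ge2$ and
$\norm v_{Y(J)}+\norm F_{L^4}+\#\B\le K$, then
\begin{equation}\label{balance}
M(v(t))=M(u_0)-2a^3\sum_{\al\in\B}z_\al^3\int_{[0,\theta]\cap J_\al}c_\al(s)\,ds
+O(K^CN^{-c}),
\end{equation}
where $J_\al=\{s:t_\al+\la_\al^2s\in J\}$.
\end{prop}
\begin{proof}
We have $iv_t+\De v=-|u|^2u$ and $v(0)=u_0$. Thus
\[
M(v(t))-M(u_0)=-2\Im\int_J\int|u|^2F\bar v\,dx\,dt.
\]
Expand $|u|^2=|v+F|^2$. The term $|v|^2|F|^2$ is real and drops out, so the right
side equals
\begin{equation}\label{three}
-2\Im\big[\La_J(v,v,F,v)+\La_J(F,v,F,v)+\La_J(F,F,F,v)\big].
\end{equation}
Replace $v$ by the function $v_\delta$ of Lemma~\ref{lem:packets}, with error
$O(K^C\delta)$. Expand $F$ and $v_\delta$, and apply \eqref{tuple} to each of the
$O((K/\delta)^C)$ resulting terms. The waves $\widetilde W_\al$ are independent, and
$\E W=\E W^2=0$. Therefore the first two forms in \eqref{three} have zero
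expectation. In the third, only terms with three equal sites remain. Thus the
bracket equals
\[
a^3\sum_\al z_\al^3\int_{J_\al}\jp{H,\al^{-1}v_\delta}\,ds
+O\big(K^C\delta+(K/\delta)^CN^{-1/8}\big).
\]
Changing $v_\delta$ back to $v$ costs $O(K\delta\log^3N)$. Apply
Lemma~\ref{lem:source} to each $\al^{-1}v$, and take $\delta=N^{-c}$ with $c$ small.
\end{proof}

\subsection{Concentration sites}
The next lemma supplies sites at which mass can be removed. It also fixes the
parameter $\theta$.

\begin{lem}\label{lem:site}
For $M\ge1$ there are $c_0,\theta\in(0,1)$, depending only on $M$, with the
following property. Suppose that on a compact interval $I$,
\[
\sup_IM(v(t))\le2M,\qquad\norm{(i\partial_t+\De)v}_{L^{4/3}(I)}\le8,\qquad
\norm v_{L^4(I)}=1.
\]
Then there is $\al\in\A$ with $I_\al\subset I$ and
$\min_{[0,\theta]}c_\al\ge2c_0$.
\end{lem}
\begin{proof}
Constants in this proof depend on $M$ but not on $\theta$. In
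$\La_I(v,v,v,v)=1$, replace the first three entries by $v_\delta$, with a small
absolute $\delta$. We find an interval $J\subset I$ and $g_1,g_2,g_3\in\G$ with
\[
|\La_J(g_1\psi,g_2\psi,g_3\psi,v)|\gtrsim1.
\]
Work for the moment in the coordinates in which $g_1$ is the identity.
Lemma~\ref{lem:decay} gives $|g_2|,|g_3|\les1$. Hence
$\phi=\psi\cdot\overline{g_2\psi}\cdot g_3\psi$ satisfies
$\norm{\phi(t)}_{L^2_x}\les\jp t^{-2}$. It follows that $|J|\gtrsim1$, and that
$|\jp{\phi(t_1),v(t_1)}|\gtrsim1$ at some $t_1\in J$ with $|t_1|\les1$.

The function $\phi(t_1)$ is bounded in $L^1_x\cap H^1_x$. With
$h_\kappa=\kappa^{-2}h(\cdot/\kappa)/\int h$, we have
$\norm{\phi(t_1)-h_\kappa*\phi(t_1)}_{L^2_x}\les\kappa$. Thus, for all small
$\kappa$, some translate of $h_\kappa$ has inner product $\gtrsim1$ in modulus with
$v(t_1)$. Choose $\kappa$ comparable to a small constant, so that $\kappa^2\le|J|$
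and the corresponding scale in the original coordinates is dyadic.

In the original coordinates we have found $g\in\G$ with dyadic scale such that
\[
|\jp{h,(g^{-1}v)(0)}|\ge4c_0,
\]
where $c_0=c_0(M)>0$. Moreover, the image of $I$ in the time variable of $g^{-1}v$
contains $0$ and has length at least one. By \eqref{relative}, there is a site $\al$
with the same scale as $g$ and with $I_\al\subset I$, such that the time, space and
velocity parameters of $g^{-1}\al$ are $O(\theta)$. By \eqref{holder} and the
smoothness of $h$,
\[
\jp{h,(\al^{-1}v)(s)}=\zeta\,\jp{h,(g^{-1}v)(0)}+O(\theta^{1/4}),\qquad
0\le s\le\theta,
\]
for some $\zeta$ of modulus one. For one of the four values of $\zeta_\al$, the
main term has imaginary part at least $2\sqrt2\,c_0$. We conclude by taking $\theta$
small.
\end{proof}

From now on $M$, $c_0$ and $\theta$ are fixed.

\begin{lem}\label{lem:overlap}
Suppose that $\sup_JM(v(t))\le4M$ on an interval $J$. Let $\B$ be a set of sites
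with $I_\al\subset J$ and $\min c_\al\ge c_0$. Then each time belongs to $O_M(1)$ of
the intervals $I_\al$, $\al\in\B$, and $\#\B\les_M\norm v_{L^4(J)}^4$.
\end{lem}
\begin{proof}
Fix $t$. For $\al\in\B$ with $t\in I_\al$, let $h_\al=(\al h)(t)$, where $h$ is
regarded as independent of time. Then $\norm{h_\al}_{L^2_x}=\norm h_{L^2_x}$ and
$|\jp{h_\al,v(t)}|\ge c_0$.

If $t\in I_\al\cap I_\beta$ and $|\al^{-1}\beta|$ is large, then $h_\al$ and
$h_\beta$ are far apart in scale, position or frequency. So there is $\rho=\rho(M)$
such that $|\jp{h_\al,h_\beta}|\le c_0^2/(8M)$ whenever $|\al^{-1}\beta|>\rho$. Take
a family of $n$ sites which are pairwise separated in this sense. Pairing $v(t)$
with a suitable unimodular combination of the $h_\al$ gives
\[
c_0^2n^2\le4M\Big(n\norm h_{L^2_x}^2+\frac{c_0^2n^2}{8M}\Big),
\]
so $n\les_M1$. Selecting such a family greedily and using \eqref{count} proves the
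overlap bound.

Finally, H\"older's inequality gives
$\norm v_{L^4(I_\al)}^4\gtrsim\theta c_0^4$ for $\al\in\B$. Summing and using the
overlap bound gives the estimate on $\#\B$.
\end{proof}

\subsection{Self-consistent placement}
Let $\ep>0$ be small depending on $M$. We set
\begin{equation}\label{parameters}
a=\ep^5,\qquad S=\Big\lceil\frac{2M}{\theta c_0a^3}\Big\rceil,\qquad
N=\lceil a^{-C_2}\rceil,
\end{equation}
where $C_2$ is a large absolute constant. Let $\A_+=\{\al\in\A:t_\al\ge0\}$. We
first allow only finitely many sites.

\begin{prop}\label{prop:fixed}
Let $M(u_0)\le M$, and let $\F\subset\A_+$ be finite. There is a wave
$F=a\sum_{\al\in\F}z_\al W_\al$, with $0\le z_\al\le1$, such that
\begin{equation}\label{small}
\#\{\al:z_\al\ne0\}\les_MS,\qquad\norm F_{L^4}\le\ep,
\end{equation}
and the following holds. Let $u$ be the solution with data $u_0+F(0)$ and lifespan
$[0,T)$, and let $v=u-F$. Then one of the following occurs:
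\begin{enumerate}
\item $\norm v_{L^4([0,T))}^4\le S$.
\item There are $t_1<T$ and $\al\in\A_+\setminus\F$ with
$\norm v_{L^4([0,t_1])}^4=S$, $I_\al\subset[0,t_1]$ and $\min c_\al\ge2c_0$.
\end{enumerate}
\end{prop}
\begin{proof}
For any $z\in[0,1]^\F$, define $F$, $u$, $T$ and $v$ as in the statement. Put
\[
\Gamma(t)=\max\Big\{\frac1{2M}\sup_{0\le t'\le t}M(v(t')),\ \
\frac1S\norm v_{L^4([0,t])}^4\Big\}\quad(t<T),
\]
and $\Gamma(t)=\infty$ for $t\ge T$. Let $\chi(x)=\min\{1,\max\{0,x-1\}\}$. We
define a map $z\mapsto z'$ of the cube $[0,1]^\F$ into itself by
\begin{equation}\label{feedback}
z_\al'=\chi\Big(c_0^{-1}\min_{[0,\theta]}c_\al\Big)\,
\Big(1-\chi\big(\Gamma(\max I_\al)\big)\Big),
\end{equation}
with $z_\al'=0$ if $\max I_\al\ge T$.

This map is continuous. If $\max I_\al<T$, then $v=e^{it\De}u_0+\mathcal D(|u|^2u)$
depends continuously on $z$ in $C_tL^2_x\cap L^4$ on $[0,\max I_\al]$, by
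Lemma~\ref{lem:local}. If $\max I_\al\ge T$, then $\Gamma>2$ at some time before
$T$. This persists for nearby $z$, so $z_\al'$ vanishes in a neighborhood. By
Brouwer's theorem the map has a fixed point $z$, which we now use.

Let $\B=\{\al:z_\al\ne0\}$. By \eqref{feedback}, every $\al\in\B$ satisfies
$\min c_\al\ge c_0$ and $\Gamma(\max I_\al)<2$. By Lemma~\ref{lem:overlap}, the
intervals $I_\al$ have overlap $O_M(1)$ and $\#\B\les_MS\les_Ma^{-3}$. If $C_2$ is
large, Lemma~\ref{lem:cost} gives
\[
\norm F_{L^4}^4\les_Ma^4\cdot a^{-3}\log^6(1/a)=\ep^5\log^6(\ep^{-5}).
\]
This proves \eqref{small}.

Suppose that $\Gamma(t)\le2$. Since $(i\partial_t+\De)v=-|u|^2u$,
Proposition~\ref{prop:mass} applies on $[0,t]$ with $K\les_Ma^{-3}$. If $C_2$ is
large, its error term is at most $1/2$. All the integrands in \eqref{balance} are at
least $c_0$. Hence
\begin{equation}\label{drain}
M(v(t))\le M+\tfrac12-2a^3\theta c_0\,
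\#\{\al:z_\al=1,\ I_\al\subset[0,t]\}.
\end{equation}
In particular $M(v(t))\le\frac32M$. By continuity in time, it follows that
$\Gamma(t)\le1$ as long as $\norm v_{L^4([0,t])}^4\le S$.

If (1) fails, choose $t_1<T$ with $\norm v_{L^4([0,t_1])}^4=S$. Then
$\Gamma(t_1)\le1$. Split $[0,t_1]$ into $S$ intervals $I$ with
$\norm v_{L^4(I)}=1$. On each of them $\norm u_{L^4(I)}\le2$, so
Lemma~\ref{lem:site} applies. We obtain $S$ distinct sites with
$I_\al\subset[0,t_1]$ and $\min c_\al\ge2c_0$. If all of them belonged to $\F$, then
\eqref{feedback} would give $z_\al=1$ for each. Then \eqref{drain} and
\eqref{parameters} would give $M(v(t_1))\le M+\frac12-4M<0$. So one of these sites
lies outside $\F$, which is (2).
\end{proof}

\section{Proofs of Theorem~\ref{thm:quant}, Theorem~\ref{thm:generic}, and
Corollary~\ref{cor}}
It remains to remove the restriction to finitely many sites. We show that waves
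placed at sites escaping to infinity in $\G$ are too weak to create a concentration
there.

\begin{proof}[Proof of Theorem~\ref{thm:quant}]
Keep the parameters \eqref{parameters}. Call a wave $F$ \emph{admissible} if it has
the form $a\sum z_\al W_\al$, with $0\le z_\al\le1$, and satisfies \eqref{small}.
Then $w=F(0)$ is a Schwartz function, $\norm w_\X\le\ep$, and
$\norm w_{L^2_x}\les_MSN^C$. The last bound is at most $\ep^{-C}$ after enlarging
$C$. It suffices to find an admissible $F$ for which $v=u-F$ satisfies
\begin{equation}\label{goal}
\norm v_{L^4([0,T))}^4\le2S.
\end{equation}
Indeed, Lemma~\ref{lem:local} then gives $T=\infty$, and
$\norm u_{L^4([0,\infty))}\les_M\ep^{-15/4}$, which is less than $\ep^{-4}$ for
small $\ep$.

Suppose that no admissible wave satisfies \eqref{goal}. Apply
Proposition~\ref{prop:fixed} to $\F_k=\{\al\in\A_+:|\al|\le k\}$, which is finite by
\eqref{count}. We obtain $F_k$, $u_k$ and $v_k=u_k-F_k$. Alternative (2) holds for
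every $k$, with a time $t_k$ and a site $\al_k$ such that $|\al_k|>k$.

The number of terms in $F_k$ is bounded. Pass to a subsequence along which each term
either has a constant site and a convergent coefficient, or has a site with
$|\al|\to\infty$. Terms of the second kind tend weakly to zero, by
Lemma~\ref{lem:decay}. Hence $F_k=F+F_k'$, where $F$ is a finite sum,
$F_k'\rightharpoonup0$ in $L^4$, and $F_k'(0)\rightharpoonup0$ in $L^2_x$. By weak
lower semicontinuity $F$ is admissible, and $\norm{F_k'}_{L^4}\le2\ep$. Let $u$ be
the solution with data $u_0+F(0)$, and let $v=u-F$. Since \eqref{goal} fails, there
is $T'$ in the lifespan of $u$ with $\norm v_{L^4([0,T'])}^4=2S$.

Let $u_k'$ be the small global solution with data $F_k'(0)$. We claim that
\begin{equation}\label{decouple}
\norm{u\,u_k'}_{L^2([0,T'])}\to0.
\end{equation}
The sequence $u_k'$ is bounded in $L^\infty_tL^2_x\cap L^4$. By the local smoothing
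estimate \cite{CS} and the Christ--Kiselev lemma \cite{CK}, it is bounded in
$L^2_tH^{1/2}_x$ on compact subsets of spacetime. The equation controls its time
derivative in $L^{4/3}_tH^{-2}_x$ on such sets. So the sequence is precompact in
$L^2_{\mathrm{loc}}$, and hence in $L^3_{\mathrm{loc}}$. Any limit is an $L^4$
solution of \eqref{NLS} with zero data, and therefore vanishes. Thus $u_k'\to0$ in
$L^2_{\mathrm{loc}}$. Approximating $u$ in $L^4([0,T'])$ by bounded compactly
supported functions proves \eqref{decouple}.

By \eqref{decouple}, the function $u+u_k'$ satisfies the Duhamel equation with data
$u_0+F_k(0)$, up to an error tending to zero in $L^4([0,T'])$. By
Lemma~\ref{lem:local}, $u_k$ exists on $[0,T']$ for large $k$, and
\begin{equation}\label{close}
\norm{v_k-v}_{L^4([0,T'])}\le\norm{u_k'-F_k'}_{L^4}+o(1)\les\ep^3+o(1).
\end{equation}
In particular $\norm{v_k}_{L^4([0,T'])}^4>S$ for large $k$. Thus $t_k<T'$ and
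$I_{\al_k}\subset[0,T']$.

Let $h_k=\la_{\al_k}^{-2}\,\al_k(\one_{[0,\theta]}h)$. Then
$\norm{h_k}_{L^{4/3}}\les1$ and $|h_k|\les|\al_k\Phi|^3$. By Lemma~\ref{lem:decay}
and H\"older's inequality, $\iint|h_k|\Phi\to0$. Hence $h_k\rightharpoonup0$ in
$L^{4/3}$. Alternative (2) for $v_k$ and \eqref{close} now give
\[
2\theta c_0\le\Im\int_0^{T'}\jp{h_k,v_k}\,dt
\le\Big|\int_0^{T'}\jp{h_k,v}\,dt\Big|+C\ep^3+o(1)=C\ep^3+o(1).
\]
Since $\theta c_0$ depends only on $M$, this is a contradiction for
$\ep\le\ep_0(M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
The set of data that scatter forward is open in $\X$, by Lemma~\ref{lem:local}(2) on
$I=[0,\infty)$. By Theorem~\ref{thm:quant}, its closure contains $L^2_x$, which is
dense in $\X$. Complex conjugation is an isometry of $\X$ and reverses the direction
of time. So the set of data that scatter backward is also open and dense, and so is
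the intersection of the two sets.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Apply Theorem~\ref{thm:quant} to $u(0)$ along a sequence $\ep_n\to0$. The
convergence on $[0,T']$ follows from Lemma~\ref{lem:local}(2) with $\tilde u=u$.
\end{proof}

\end{document}
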